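\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{quest}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\bs}{\backslash}

\title{Monodromy of hypersurfaces in quotients of bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Delta$ be a discrete group of automorphisms of an irreducible bounded symmetric domain $\Omega$ of rank $r \geq 2$. We show that if $\Delta \bs \Omega$ contains an analytic subvariety of finite volume and of codimension at most $r/2$, then $\Delta$ is a lattice, with a single exception: the totally geodesic hypersurfaces of the domains of type IV.

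It follows that the question of Griffiths and Schmid on the arithmeticity of monodromy groups has a positive answer for every hypersurface of an irreducible locally symmetric variety which is not covered by a product of balls. For instance, an irreducible divisor in a moduli space of polarized K3 surfaces either is a Noether-Lefschetz divisor, or has monodromy of finite index.
\end{abstract}

\section{Introduction}

Let $S$ be a smooth connected quasi-projective variety, carrying a polarized variation of integral Hodge structure with fibre $\Lambda$. The image $\Delta$ of $\pi_1(S)$ in $\mathrm{GL}(\Lambda)$ is the \emph{monodromy group} of the variation. It is called \emph{arithmetic} if it has finite index in the group of integral points of its Zariski closure, and \emph{thin} otherwise. Hodge theory describes the Zariski closure quite precisely, but it says much less about the group $\Delta$ itself.

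\begin{quest}[Griffiths-Schmid \cite{GS75}] \label{questGS}
Is the monodromy group $\Delta$ arithmetic?
\end{quest}

In this generality the answer is negative, as was shown by Deligne and Mostow \cite{DM86} and by Nori \cite{nori86}. More thin examples have been found since then, notably by Brav and Thomas \cite{BT14}. The problem has thus become to find geometric conditions which force arithmeticity (see \cite{sarnak}). We study it here for the variations whose period domain is a bounded symmetric domain, and whose number of moduli is close to the largest possible one.
\medskip

Let $\Omega$ be a bounded symmetric domain, let $G = \mathrm{Aut}(\Omega)^0$, and let $\Gamma \subset G$ be an irreducible arithmetic lattice. The quotient $X = \Gamma \bs \Omega$ is quasi-projective \cite{BB66}. If $V \subset X$ is an irreducible closed algebraic subvariety, we choose an irreducible component $Y$ of its preimage in $\Omega$, and we define the \emph{monodromy group of $V$} to be
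$$
\Delta_V = \{ \gamma \in \Gamma \; ; \; \gamma Y = Y \}.
$$
When $\Gamma$ is torsion free, this is the image in $\Gamma$ of the fundamental group of $V_\reg$, or of any resolution of $V$. The index $[\Gamma : \Delta_V]$ is the number of irreducible components of the preimage of $V$.

There are two classical ways of proving that such an index is finite. The first one is a Lefschetz theorem. It applies to general hyperplane sections and, after Nori \cite{nori83} and Napier-Ramachandran \cite{NR98}, to immersed subvarieties with ample normal bundle. However, the singularities of $V$ lower the degree of the normal bundle of its normalization, and an ample divisor may very well have monodromy of infinite index: this happens for totally geodesic divisors. The second way is to exhibit many reflections or unipotent elements in the monodromy group, as in \cite{beauville, venky}; a general criterion of this kind is due to Benoist and Miquel \cite{BM20}. It requires a good knowledge of the degenerations of the family, and there may be no degeneration at all.

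The purpose of this article is to show that in higher rank a condition on the dimension is enough, whatever the singularities of $V$ and its behaviour at infinity. Our first result does not even require an ambient lattice.

\begin{thm} \label{thmdiscrete}
Let $\Omega$ be an irreducible bounded symmetric domain of rank $r \geq 2$, and let $\Delta \subset G$ be a discrete subgroup. Let $Y \subset \Omega$ be a non-empty closed $\Delta$-invariant analytic subset of pure codimension $c$, with $1 \leq c \leq \frac{r}{2}$. If $\Delta \bs Y$ has finite volume, then one of the following holds:
\begin{enumerate}
\itemsep0em
\item $\Delta$ is a lattice in $G$;
\item $\Omega$ is of type IV, $c = 1$, and the irreducible components of $Y$ are totally geodesic.
\end{enumerate}
\end{thm}

Volumes are computed with the Bergman metric. The domains of type IV are those attached to the groups $\mathrm{SO}(2,n)$, $n \geq 3$; the Siegel half-space $\mathbb H_2$ is the case $n = 3$. We deduce the following answer to Question \ref{questGS}.

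\begin{thm} \label{thmmonodromy}
Assume that $\Omega$ is irreducible of rank $r \geq 2$, and let $V \subset X$ be an irreducible subvariety with $\mathrm{codim}\, V \leq \frac{r}{2}$. Then $\Delta_V$ is arithmetic. More precisely, $\Delta_V$ has finite index in $\Gamma$, unless $\Omega$ is of type IV and $V$ is a totally geodesic hypersurface.
\end{thm}

For hypersurfaces, one factor of higher rank is sufficient.

\begin{thm} \label{thmreducible}
Assume that $\Omega$ is reducible, and that one of its irreducible factors has rank at least $2$. Then the monodromy group of any irreducible hypersurface of $X$ has finite index in $\Gamma$.
\end{thm}

Thus a hypersurface with thin monodromy can only exist if $\Omega$ is a product of balls. We do not treat these domains, and both for the ball and for the bidisc the statement is false. Indeed, the Cartwright-Steger surface is an arithmetic ball quotient which fibres over an elliptic curve (see \cite{CKY17}). The monodromy group of a general fibre is an infinite normal subgroup of infinite index, so it is thin. On Hilbert modular surfaces, thin monodromy occurs for the Teichm\"uller curves of McMullen \cite{mcmullen}. The latter are also curves in a quotient of $\mathbb H_2$, so the bound on the codimension in Theorems \ref{thmdiscrete} and \ref{thmmonodromy} is optimal for this domain. We make no claim of optimality for the other ones.
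\medskip

Our method is to compare the growth of $Y$ with the decay of the matrix coefficients of $L^2(\Delta \bs G)$. Spectral gaps were used to bound the growth of discrete groups of infinite covolume by Corlette \cite{corlette}, Leuzinger \cite{leuzinger} and Quint \cite{quint}, and Fr\k{a}czyk and Lowe \cite{FL24} played the decay of matrix coefficients against the volume growth of minimal submanifolds. Their work, and that of Connell, McReynolds and Wang \cite{CMW} on homological dimension, are the closest to Theorem \ref{thmdiscrete} that we know of. In higher rank they concern cycles whose codimension is small compared with the rank. The hypersurfaces of a domain of rank $2$ cannot be handled by a strict inequality between universal exponents, since totally geodesic examples do exist. The main point will be to analyse a case of equality.

Let us describe the argument for $c = 1$. We cut $Y$ by totally geodesic bidiscs, and we lift to the resulting curves the geodesics of the first factor. This defines a flow which preserves a finite measure. Since the two factors are conjugate under $G$, the speed of the second coordinate has quadratic mean $1$. If this speed is not constant, its mean is less than $1$, and this produces more returns to a compact subset of $\Delta \bs G$ than Oh's bound \cite{oh} allows in infinite covolume. If it is constant, we get a pointwise condition on the tangent spaces of $Y$, which only totally geodesic hypersurfaces satisfy. The critical exponent $\frac12$ plays here a role similar to the one it has in the rigidity theorem of Bishop and Steger \cite{BS93}.

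\subsection{Application to orthogonal modular varieties}

Let $\Lambda$ be an integral quadratic lattice of signature $(2,n)$, with $n \geq 3$. The corresponding domain $\Omega$ is a connected component of
\begin{equation} \label{eqlieball}
\left\{ [z] \in \mathbb P(\Lambda_{\mathbb C}) \; ; \; (z,z) = 0, \; (z, \overline z) > 0 \right\}.
\end{equation}
Each $v \in \Lambda_{\mathbb R}$ with $(v,v) < 0$ defines a totally geodesic hypersurface $\Omega_v = \{ [z] \in \Omega \, ; \, (z,v) = 0 \}$. Let $\Gamma$ be a subgroup of finite index of $\mathrm O(\Lambda)$ which preserves $\Omega$. For $v \in \Lambda$, the image of $\Omega_v$ in $X = \Gamma \bs \Omega$ is called a \emph{Heegner divisor}.

\begin{corol} \label{corolheegner}
An irreducible divisor $V \subset X$ has monodromy of infinite index if and only if it is a Heegner divisor. In particular, the zero set in $\Omega$ of a non-zero modular form has finitely many irreducible components, apart from those of the form $\Omega_v$ with $v \in \Lambda$.
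\end{corol}

A Borcherds product \cite{borcherds} with non-trivial divisor has its zeros and poles along infinitely many irreducible hypersurfaces of $\Omega$. The corollary shows that this behaviour is specific to Heegner divisors.

\subsection{Application to period maps}

In terms of variations of Hodge structure, the previous corollary reads as follows.

\begin{corol} \label{corolK3}
Consider a polarized variation of integral Hodge structure over $S$, with fibre $\Lambda$ and Hodge numbers $(1,n,1)$, $n \geq 3$. Assume that its very general fibre has no non-zero Hodge class, and that its period map has generic rank at least $n-1$. Then its monodromy group has finite index in $\mathrm O(\Lambda)$.
\end{corol}

This applies to the transcendental lattice of any family of projective K3 surfaces with generic Picard number $\rho \leq 17$ and at least $19 - \rho$ moduli. It also applies to any family of cubic fourfolds with $19$ moduli whose very general member is not special.

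Finally, since Theorem \ref{thmdiscrete} holds for all discrete groups, the integral structure can be obtained as a conclusion.

\begin{corol} \label{coroldiscrete}
Let $\Omega$ be irreducible of rank $r \geq 2$. Let $S$ be a compact connected complex manifold, let $\rho : \pi_1(S) \longrightarrow G$ be a representation with discrete image, and let $f : \widetilde S \longrightarrow \Omega$ be a $\rho$-equivariant holomorphic map of generic rank at least $\dim \Omega - \frac r2$. Then the image of $\rho$ is an arithmetic lattice of $G$, unless $\Omega$ is of type IV and $f(\widetilde S)$ is a totally geodesic hypersurface.
\end{corol}

\subsection{Organization of the paper}

Section \ref{sectionflow} contains the dynamical part of the proof. We show there that in infinite covolume the conormal forms of $Y$ satisfy a pointwise identity (Proposition \ref{propbalanced}). In Section \ref{sectionirreducible}, we classify the solutions of this identity, first in general and then for the domains of type IV. This gives Theorems \ref{thmdiscrete} and \ref{thmmonodromy} and the three corollaries. Reducible domains need two additional remarks, which we postpone to Section \ref{sectionreducible}.

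\section{Subvarieties of finite volume in a quotient of infinite volume} \label{sectionflow}

In view of Theorem \ref{thmreducible}, we work with a product $\Omega = \Omega_1 \times \Omega'$, where $\Omega_1$ is irreducible of rank $r \geq 2$, and $\Omega'$ is any bounded symmetric domain, possibly a point. Accordingly, we write $G = G_1 \times G'$.

\subsection{Frames and decay of matrix coefficients}

We use the Harish-Chandra realization of $\Omega$ in its tangent space $T = T_1 \oplus T'$ at the origin $o$. The stabilizer $K$ of $o$ acts linearly on $T$, and preserves the hermitian product given by the Bergman metric. Let $\mathfrak g = \mathfrak k \oplus \mathfrak p$ be the Cartan decomposition. For $v \in T$, let $\widehat v \in \mathfrak p$ be the element such that the curve $\exp(t \widehat v) \cdot o$ has velocity $v/2$ at $t = 0$. The unit disc $\mathbb D$ is given its metric of curvature $-1$, and for $h \in \SU(1,1)$ we denote by $d(h)$ the distance from $0$ to $h \cdot 0$.

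A \emph{frame} is an ordered maximal family $(e_1, \dots, e_r)$ of orthogonal primitive tripotents of the Jordan triple system $T_1$. Geometrically, these vectors are the axes of a maximal polydisc. By the polydisc theorem (see \cite{mok89}), there is a homomorphism $\iota : \SU(1,1)^r \longrightarrow G_1$ with finite kernel, compatible with the Cartan decompositions, for which the map
$$
\mathbb D^r \longrightarrow \Omega_1, \qquad z \longmapsto \sum_i z_i e_i
$$
is equivariant. We will need the following standard facts (see \cite{loos}).

\begin{enumerate}
\item[(F1)] The group $K$ acts transitively on the set of frames. This set is stable under permutations of the $e_i$, and under multiplication of the $e_i$ by numbers of modulus $1$. The vectors of a frame are orthogonal and have the same length. Every vector of $T_1$ can be written $\sum_i x_i e_i$ with $x_i \geq 0$, for some frame.
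\item[(F2)] For any frame, there is a linear map $j : \mathrm{Sym}^2 \mathbb C^2 \longrightarrow T_1$, sending the squares of the two standard basis vectors to $e_1$ and $e_2$, such that $(j(u^2), j(v^2), e_3, \dots, e_r)$ is a frame for every orthonormal basis $(u,v)$ of $\mathbb C^2$.
\item[(F3)] If $r = 2$ and $\Omega_1$ is not of type IV, then for any frame $(e_1, e_2)$ there is a frame $(e_1, e')$ with $e'$ orthogonal to $e_2$ for the hermitian product.
\end{enumerate}

For (F2), note that the Peirce $2$-space of $e_1 + e_2$ is a triple system of type IV and of dimension at least $3$, so it contains a copy of $\mathrm{Sym}^2 \mathbb C^2$ through $e_1$ and $e_2$. In (F3), the domain is not of tube type, so the Peirce $0$-space of $e_1$ has rank one and dimension at least $2$.
\medskip

Our only input from representation theory is the following estimate.

\begin{prop}[{Oh \cite[Theorem 1.1]{oh}}] \label{propoh}
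For every $\epsilon > 0$, there is a constant $C_\epsilon$ with the following property. Let $\pi$ be a unitary representation of $G_1$ without non-zero invariant vectors, and let $u$ be a vector fixed by $K \cap G_1$. Then, for all $h \in \SU(1,1)^r$,
$$
\abs{ \left\langle \pi(\iota(h)) u, u \right\rangle } \leq C_\epsilon \, \norm{u}^2 \exp \Big( - \big( \tfrac12 - \epsilon \big) \sum_{i=1}^r d(h_i) \Big).
$$
\end{prop}

This is Oh's theorem for the simply connected algebraic cover of $G_1$, and for the strongly orthogonal system formed by the $r$ long positive restricted roots. These roots are those of the factors of $\SU(1,1)^r$, and each of them contributes a Harish-Chandra function of size $O \big( (1 + d(h_i)) e^{-d(h_i)/2} \big)$.
\medskip

We fix an integer $c$ with $1 \leq c \leq \frac r2$. To any frame, we attach the $c+1$ vectors
\begin{equation} \label{eqblocks}
f_0 = e_1, \qquad f_1 = e_2, \qquad f_j = e_{2j-1} + e_{2j} \quad (2 \leq j \leq c).
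\end{equation}

\begin{defi}
A complex alternating $c$-form $\nu$ on $T$, or on $T_1$, is \emph{balanced} if for every frame
$$
\abs{\nu(e_1, f_2, \dots, f_c)} = \abs{\nu(e_2, f_2, \dots, f_c)}.
$$
\end{defi}

Let $Y \subset \Omega$ be a closed analytic subset of pure codimension $c$. If $g \in G$ and $g \cdot o \in Y_\reg$, we let $W_g = g^{-1}_\ast (T_{g \cdot o} Y) \subset T$. Let $\nu_g$ be a generator of norm $1$ of $\bigwedge^c (T/W_g)^\ast$, seen as a $c$-form on $T$. It is well defined up to a factor of modulus $1$. The rest of this section is devoted to the next statement.

\begin{prop} \label{propbalanced}
Let $\Delta \subset G$ be a discrete subgroup preserving $Y$. Assume that $\Delta \bs Y$ has finite volume, and that $L^2(\Delta \bs G)$ has no non-zero $G_1$-invariant vector. Then all the forms $\nu_g$ are balanced.
\end{prop}

\subsection{A flow on the bundle of frames over $Y$}

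Fix a frame. Composing $\iota$ with the block diagonal embedding given by \eqref{eqblocks}, we obtain a homomorphism $\SU(1,1)^{c+1} \longrightarrow G_1$, for which the map
$$
\varphi : \mathbb D^{c+1} \longrightarrow \Omega, \qquad \varphi(z_0, \dots, z_c) = \sum_{j=0}^c z_j f_j
$$
is equivariant. We omit this homomorphism from the notation. Let $a_t = \exp(t \widehat{f_0})$, and let $L = \SU(1,1)^c$ be the product of the factors of indices $1, \dots, c$. Then $a_t$ commutes with $L$, and $d(a_t) = \abs t$. The Lie algebra of $L$ splits as $\mathfrak l = \mathfrak t \oplus \mathfrak q$, where $\mathfrak t \subset \mathfrak k$ has dimension $c$, and where $\mathfrak q \subset \mathfrak p$ corresponds to the complex span of $f_1, \dots, f_c$.

We endow $\mathfrak g$ with a $K$-invariant scalar product which makes $\mathfrak k$ and $\mathfrak p$ orthogonal, and which is given by the Bergman metric on $\mathfrak p$. Elements of $\mathfrak g$ are seen as left invariant vector fields on $G$. Consider the submanifold
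$$
I = \{ g \in G \; ; \; g \cdot o \in Y_\reg \},
$$
with its Riemannian measure $m$. Its tangent space at $g$ is $\mathfrak k \oplus \widehat{W_g}$. The measure $m$ is invariant under $\Delta$ on the left and under $K$ on the right. Since $I \longrightarrow Y_\reg$ is a Riemannian submersion with fibre $K$, we have $m(\Delta \bs I) < \infty$.

For $0 \leq j \leq c$, we define a bounded continuous function on $\Delta \bs I$ by
$$
J_j(g) = \abs{\nu_g(f_0, \dots, f_{j-1}, f_{j+1}, \dots, f_c)}.
$$
We have $W_{gk} = k^{-1} W_g$ for $k \in K$. By (F1), the conclusion of Proposition \ref{propbalanced} is therefore equivalent to the equality $J_0 = J_1$ on $I$. Moreover, some element of $K$ exchanges $e_1$ and $e_2$ and fixes the other $e_i$, so that
\begin{equation} \label{eqsymmetry}
\int_{\Delta \bs I} J_0^2 \, dm = \int_{\Delta \bs I} J_1^2 \, dm.
\end{equation}
If these integrals vanish, there is nothing to prove. We assume from now on that they do not, and we rescale $m$ so that they are equal to $1$. We let
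$$
I^\circ = \{ g \in I \; ; \; J_0(g) \neq 0 \}, \qquad M = \Delta \bs I^\circ, \qquad \mu = J_0^2 \, m.
$$
Then $\mu$ is a probability measure on the manifold $M$.

For $g \in I^\circ$, the span of $f_1, \dots, f_c$ is a complement to $W_g$. Hence there are unique complex numbers $w_j(g)$ such that $f_0 + \sum_{j \geq 1} w_j(g) f_j \in W_g$, and Cramer's rule gives
\begin{equation} \label{eqcramer}
\abs{w_j} = \frac{J_j}{J_0}, \qquad \int_M \abs{w_j} \, d\mu = \int_{\Delta \bs I} J_0 J_j \, dm < \infty.
\end{equation}
The vector field
$$
\xi = \widehat{f_0} + \sum_{j=1}^c \widehat{w_j f_j}
$$
is smooth, $\Delta$-invariant and tangent to $I^\circ$. Let $\Phi_t$ be its maximal local flow, on $I^\circ$ or on $M$. As long as it is defined, a positive trajectory has the form
\begin{equation} \label{eqtrajectory}
\Phi_t(g) = g \, a_t \, h(t), \quad h(t) \in L, \qquad d(h_j(t)) \leq \lambda_j(g,t) := \int_0^t \abs{w_j(\Phi_s(g))} \, ds,
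\end{equation}
since the point $h_j(t) \cdot 0 \in \mathbb D$ moves at speed $\abs{w_j}$.

\begin{lem} \label{leminvariant}
The local flow $\Phi_t$ preserves the measure $\mu$.
\end{lem}

\begin{proof}
Let $\beta$ be the contraction of the bi-invariant volume form of $G$ with a generator of $\bigwedge^{3c} \mathfrak l$. Since $\mathfrak l$ is semisimple and commutes with $\widehat{f_0}$, we have
$$
i_Z \beta = 0, \quad \mathcal L_Z \beta = 0 \quad (Z \in \mathfrak l), \qquad \mathcal L_{\widehat{f_0}} \beta = 0.
$$
By Cartan's formula, $i_Z d\beta = 0$ for all $Z \in \mathfrak l$. As the degree of $d\beta$ is larger than the codimension of $\mathfrak l$, this gives $d\beta = 0$.

Let $Z_1, \dots, Z_c$ be an orthonormal basis of $\mathfrak t$, and let $\theta_j = \langle Z_j, \cdot \rangle$ be the corresponding left invariant $1$-forms. The form
$$
\sigma = \theta_1 \wedge \dots \wedge \theta_c \wedge \beta
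$$
has degree $\dim G - 2c = \dim I$. Up to a constant, it is the pull-back of the volume form of $\mathfrak q^\perp \subset \mathfrak g$ by the orthogonal projection. Its restriction to $I$ is thus $m$ times a constant multiple of the real Jacobian of the projection $\widehat{W_g} \longrightarrow \mathfrak q^\perp \cap \mathfrak p$. Complementary minors of a unitary matrix have the same modulus, so this Jacobian is also that of the projection $\mathfrak q \longrightarrow \widehat{W_g}{}^\perp \cap \mathfrak p$, which is a constant multiple of $J_0^2$. Hence $\mu$ is proportional to $\abs \sigma$, and it is enough to show that $\mathcal L_\xi \sigma = 0$ on $I^\circ$.

At every point, $\xi - \widehat{f_0}$ belongs to $\mathfrak l$. In restriction to $I^\circ$, we then have
$$
\mathcal L_\xi \beta = d \, i_\xi \beta = d \, i_{\widehat{f_0}} \beta = \mathcal L_{\widehat{f_0}} \beta = 0.
$$
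Next, $\theta_j(\xi) = 0$, so $\mathcal L_\xi \theta_j = i_\xi d\theta_j$. This $1$-form vanishes on $Z_j$, because $\xi$ takes its values in $\mathfrak p$ and $[\mathfrak p, \mathfrak k] \subset \mathfrak p$. Consequently, the form
$$
\theta_1 \wedge \dots \wedge \mathcal L_\xi \theta_j \wedge \dots \wedge \theta_c \wedge \beta
$$
has zero contraction with $Z_j$. It has top degree on $I^\circ$, and $Z_j$ is a non-zero tangent vector to $I^\circ$, so it vanishes. Summing over $j$ ends the proof.
\end{proof}

A trajectory could \emph{a priori} stop in finite time, by escaping to infinity or by reaching a singular point of $Y$ or a zero of $J_0$. The next lemma is the place where we use that $Y$ is a closed analytic set.

\begin{lem} \label{lemcomplete}
For $\mu$-almost every $x \in M$, the point $\Phi_t(x)$ is defined for all $t \geq 0$.
\end{lem}

\begin{proof}
Let $\tau(x) \in \; ]0, \infty]$ be the lifetime of the positive trajectory of $x$. By Lemma \ref{leminvariant}, $\Phi_s$ is a measure preserving injection of $\{ \tau > s \}$ into $M$. Hence, for all $t > 0$,
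$$
\int_M \int_0^{\min(t, \tau(x))} \abs{w_j(\Phi_s(x))} \, ds \, d\mu(x) \leq t \int_M \abs{w_j} \, d\mu < \infty.
$$
It follows that almost every $x$ with $\tau(x) < \infty$ belongs to the measurable set $N$ of points whose trajectory has finite lifetime and finite length. We have to show that $\mu(N) = 0$.

Let $g \in I^\circ$, and consider the closed analytic subset $C_g = \{ z \in \mathbb D^{c+1} \, ; \, g \cdot \varphi(z) \in Y \}$. We say that $z \in C_g$ is \emph{good} if $Y$ is smooth at $g \cdot \varphi(z)$, and if $\{ z_0 \} \times \mathbb D^c$ is sent by $g \circ \varphi$ to a submanifold which is transverse to $Y$ at this point. If $z = h \cdot 0$ with $h \in \SU(1,1)^{c+1}$, this means that $gh \in I^\circ$. Near a good point, $C_g$ is a smooth curve. The origin is good, so it lies on a unique irreducible component $C$ of $C_g$, which is a curve. The points of $C$ sent to the singular locus of $Y$ form a discrete set. On the complement of these points in the normalization of $C$, transversality fails at the zeros of a non-zero holomorphic section of a line bundle. Thus, only countably many points of $C$ are not good.

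By \eqref{eqtrajectory}, the trajectory of $g$ defines a path $z(t) = (\tanh \frac t2, h(t) \cdot 0)$ of good points, which stays in $C$. If the class of $g$ belongs to $N$, then $\Phi_t(g)$ has a limit in $G$ as $t \to \tau(g)$. This limit is not in $I^\circ$, by maximality of $\tau(g)$. Therefore $C$ contains a point which is not good, and whose coordinate $z_0$ lies in $]0,1[$.

Now let $k_\theta \in K$ be the rotation of angle $\theta$ in the factor of index $0$. Right multiplication by $k_\theta$ preserves $M$ and $\mu$, and replacing $g$ by $g k_\theta$ rotates the coordinate $z_0$ of the curve $C$. By what precedes, the class of $g k_\theta$ lies in $N$ for at most countably many $\theta$. Fubini's theorem gives $\mu(N) = 0$.
\end{proof}

\subsection{Counting the returns. Proof of Proposition \ref{propbalanced}}

\begin{proof}[Proof of Proposition \ref{propbalanced}]
Suppose that $J_0 \neq J_1$ at some point of $I$, and let $\ell = \int_M \abs{w_1} \, d\mu$. By \eqref{eqsymmetry} and \eqref{eqcramer},
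$$
2 - 2 \ell = \int_{\Delta \bs I} (J_0 - J_1)^2 \, dm > 0.
$$
We can then pick $\ell'$ with $\ell < \ell' < 1$. Let $\delta = 1 - \ell/\ell' > 0$. Choose $R > 0$ and a compact subset $B \subset M$ such that
$$
\frac 1R \sum_{j=2}^c \int_M \abs{w_j} \, d\mu \leq \frac \delta 4, \qquad \mu(M \setminus B) \leq \frac \delta 8.
$$
For $t > 0$, let $A_t$ be the set of points $x \in B$ such that $\Phi_t(x)$ is defined, and
$$
\Phi_t(x) \in B, \qquad \lambda_1(x,t) \leq \ell' t, \qquad \lambda_j(x,t) \leq R t \quad (2 \leq j \leq c).
$$
By Lemmas \ref{leminvariant} and \ref{lemcomplete}, the mean of $\lambda_j(\cdot, t)$ is $t \int_M \abs{w_j} d\mu$. Markov's inequality yields
\begin{equation} \label{eqAt}
\mu(A_t) \geq 1 - \frac{\ell}{\ell'} - \frac \delta 4 - 2 \cdot \frac \delta 8 = \frac \delta 2.
\end{equation}

We now thicken these sets in the direction of $L$. Let $U = \{ h \in L \, ; \, d(h_j) \leq 1 \text{ for all } j \}$. The map
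$$
M \times \mathfrak q \longrightarrow \Delta \bs G, \qquad (x, q) \longmapsto x \exp(q)
$$
is a local diffeomorphism along $M \times \{ 0 \}$, by definition of $I^\circ$. Hence there are a ball $P \subset \mathfrak q$ centered at $0$ with $\exp(P) \subset U$, and a finite cover of $B$ by open sets $O_i \subset M$, such that this map is injective on each $O_i \times P$, with Jacobian bounded from below. One of the $O_i$ contains a fixed proportion of the mass of $A_t$. With \eqref{eqAt}, this gives a constant $\kappa > 0$, independent of $t$, such that the Haar measure of $A_t U$ satisfies
\begin{equation} \label{eqthick}
\vol(A_t U) \geq \kappa.
\end{equation}

Let $Q = BUK$. This is a compact subset of $\Delta \bs G$, and its characteristic function $\mathbf 1_Q$ is a $K$-invariant vector of the representation $\pi$ of $G$ on $L^2(\Delta \bs G)$. We let
$$
L_t = \{ h \in L \; ; \; d(h_1) \leq \ell' t + 2, \;\; d(h_j) \leq Rt + 2 \; \text{ for } j \geq 2 \},
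$$
and we estimate in two ways the integral
$$
\mathcal N(t) = \int_{L_t} \left\langle \pi(a_t h) \mathbf 1_Q, \mathbf 1_Q \right\rangle dh = \int_Q \left( \int_{L_t} \mathbf 1_Q(y \, a_t \, h) \, dh \right) dy.
$$

Let $y = xu$, with $x \in A_t$ and $u \in U$. Write $\Phi_t(x) = x \, a_t \, h_x$ as in \eqref{eqtrajectory}. For any $u' \in U$, the element $h = u^{-1} h_x u'$ belongs to $L_t$, and since $a_t$ commutes with $u$,
$$
y \, a_t \, h = \Phi_t(x) \, u' \in Q.
$$
The inner integral is thus at least $\vol(U)$ for every $y \in A_t U \subset Q$. By \eqref{eqthick},
\begin{equation} \label{eqlower}
\mathcal N(t) \geq \kappa \, \vol(U) \qquad \text{for all } t > 0.
\end{equation}

On the other hand, the factors of indices $0$ and $1$ occupy one disc of the maximal polydisc each, while those of index $j \geq 2$ occupy two. In polar coordinates, the Haar measure of $\SU(1,1)$ has a density proportional to $\sinh s \leq e^s$, where $s = d(h)$. Proposition \ref{propoh} then gives, with constants depending on $\epsilon$ but not on $t$,
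\begin{align*}
\mathcal N(t) & \leq C \, e^{-(\frac12 - \epsilon) t} \left( \int_0^{\ell' t + 2} e^{(\frac12 + \epsilon) s} ds \right) \left( \int_0^{Rt + 2} e^{2 \epsilon s} ds \right)^{c-1} \\
& \leq C' \exp \left( - \frac{1 - \ell'}{2} \, t + \epsilon \big( 1 + \ell' + 2(c-1)R \big) \, t \right).
\end{align*}
Since $\ell' < 1$, the right hand side tends to $0$ as $t \to \infty$ if $\epsilon$ is small enough. This contradicts \eqref{eqlower}.
\end{proof}

\section{The case of equality: balanced forms and domains of type IV} \label{sectionirreducible}

\subsection{Classification of balanced forms}

\begin{prop} \label{propclassification}
Assume that $T_1$ carries a non-zero balanced $c$-form $\nu$. Then $c = 1$, the domain $\Omega_1$ is of type IV, and the kernel of $\nu$ is the orthogonal complement of $e_1 + e_2$, for some frame $(e_1, e_2)$.
\end{prop}

We start with two lemmas of linear algebra.

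\begin{lem} \label{lemspan}
Let $\nu$ be an alternating $c$-form on $T_1$, such that $\nu(e_1, \dots, e_c) = 0$ for every frame. Then $\nu = 0$.
\end{lem}

\begin{proof}
For $c = 1$, this follows from (F1). If $c \geq 2$, then $r \geq 4$, so $T_1$ is one of the spaces $\mathbb C^p \otimes \mathbb C^q$, $\bigwedge^2 \mathbb C^p$ or $\mathrm{Sym}^2 \mathbb C^p$. The complexification of $K$ acts on it through $\mathrm{GL}_p \times \mathrm{GL}_q$ or $\mathrm{GL}_p$, and $\nu$ vanishes on the orbit of $(e_1, \dots, e_c)$ under this group, since $K$ is Zariski dense in its complexification. This orbit is dense in the set of all $c$-tuples of tensors of the form $u_i \otimes v_i$, $u_i \wedge v_i$ or $u_i^2$, according to the case. Such tensors span $T_1$, so $\nu = 0$ by multilinearity.
\end{proof}

\begin{lem} \label{lemrotate}
Let $(e_1, \dots, e_r)$ be a frame.
\begin{enumerate}
\itemsep0em
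\item For any linear form $\lambda$ on $T_1$, there is a frame $(e_1', e_2', e_3, \dots, e_r)$ with $\lambda(e_1') = 0$.
\item For any alternating $2$-form $\eta$ on $T_1$, there is a frame $(e_1', e_2', e_3, \dots, e_r)$ with $\eta(e_1', e_2') = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
We take $e_1' = j(u^2)$ and $e_2' = j(v^2)$ as in (F2). The quadratic form $u \mapsto \lambda(j(u^2))$ on $\mathbb C^2$ vanishes at some unit vector, which gives the first point. The polynomial $\eta(j(u^2), j(v^2))$ is antisymmetric, has degree $2$ in each variable, and vanishes when $u$ and $v$ are proportional. It is thus equal to $\det(u,v) \, b(u,v)$, where $b$ is a symmetric bilinear form. By Takagi's factorization, $b$ is diagonal in some orthonormal basis, and this gives the second point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propclassification}]
We distinguish three cases.
\medskip

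\textbf{Case 1:} $r > 2c$. Given a frame, let $\lambda = \nu(\cdot, f_2, \dots, f_c)$. This form depends only on $e_3, \dots, e_{2c}$. Choose $e_1', e_2'$ as in the first point of Lemma \ref{lemrotate}. After exchanging $e_2'$ and $e_r$ in the new frame, the balancing condition reads $\abs{\lambda(e_r)} = \abs{\lambda(e_1')} = 0$. Thus $\nu(e_r, f_2, \dots, f_c) = 0$ for every frame. Averaging over the changes of signs of $e_4, e_6, \dots, e_{2c}$, we get $\nu(e_r, e_3, e_5, \dots, e_{2c-1}) = 0$. By Lemma \ref{lemspan}, $\nu = 0$, which was excluded.
\medskip

\textbf{Case 2:} $r = 2c \geq 4$. Given a frame, let $\eta = \nu(\cdot, \cdot, f_3, \dots, f_c)$, which depends only on $e_5, \dots, e_r$. For $1 \leq i, j \leq 4$, let $p_{ij} = \abs{\eta(e_i, e_j)}^2$. The balancing condition gives
$$
\abs{\eta(e_1, e_3 \pm e_4)}^2 = \abs{\eta(e_2, e_3 \pm e_4)}^2,
$$
and adding these two equalities, we find $p_{13} + p_{14} = p_{23} + p_{24}$. The same holds after any permutation of $e_1, \dots, e_4$, so the sum $s_i = \sum_j p_{ij}$ does not depend on $i$. Hence
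$$
2 (p_{12} - p_{34}) = s_1 + s_2 - s_3 - s_4 = 0.
$$
Applying this to the frame given by the second point of Lemma \ref{lemrotate}, we obtain $\eta(e_3, e_4) = 0$. Thus $\nu(e_3, e_4, f_3, \dots, f_c) = 0$ for every frame. As in the first case, this leads to $\nu = 0$.
\medskip

\textbf{Case 3:} $r = 2$ and $c = 1$. By (F1), $\nu$ is the hermitian product with a vector $x_1 e_1 + x_2 e_2$, where $x_1, x_2 \geq 0$. The balancing condition gives $x_1 = x_2 > 0$. If $\Omega_1$ were not of type IV, the frame $(e_1, e')$ of (F3) would satisfy $\nu(e') = 0 \neq \nu(e_1)$, a contradiction.
\end{proof}

\subsection{Case of the domains of type IV}

We use the model \eqref{eqlieball}, where $\Lambda_{\mathbb R}$ now stands for any real quadratic space of signature $(2,n)$. For $[z] \in \Omega$, let $N_z \subset \Lambda_{\mathbb R}$ be the negative definite subspace orthogonal to $z$ and $\overline z$. Once $z$ is chosen, the tangent space at $[z]$ is $z^\perp / \mathbb C z \cong N_z \otimes \mathbb C$, and its hermitian product is a positive multiple of $-(a, \overline b)$. Up to a common positive factor, the frames are the pairs
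$$
e_1 = e^{i \theta_1} (u + i u'), \qquad e_2 = e^{i \theta_2} (u - i u'),
$$
with $u, u' \in N_z$ orthonormal. In particular, $e_1 + e_2$ is a complex multiple of a real vector. By Proposition \ref{propclassification}, the kernel of a non-zero balanced linear form is then defined by the equation $(\cdot, v) = 0$, for a vector $v \in N_z$ with $(v,v) = -1$, which is unique up to sign.

\begin{lem} \label{lemgeodesic}
Let $\Omega$ be of type IV, and let $Y$ be a germ of smooth hypersurface of $\Omega$, all of whose conormal forms are balanced. Then $Y$ is an open subset of some $\Omega_v$.
\end{lem}

\begin{proof}
Let $z : Y \longrightarrow \Lambda_{\mathbb C}$ be a holomorphic lift of the inclusion. By the previous discussion, there is a smooth map $v : Y \longrightarrow \Lambda_{\mathbb R}$ such that
$$
(v,v) = -1, \qquad (v, z) = (v, \overline z) = 0, \qquad (v, \partial z) = 0.
$$
The vector $z$ and its first derivatives span a holomorphic subbundle of rank $n$ of the trivial bundle with fibre $\Lambda_{\mathbb C}$. Its orthogonal is a holomorphic subbundle of rank $2$, spanned by $z$ and $v$. We can therefore write $\overline \partial v = \alpha \, z + \alpha' \, v$, for two $(0,1)$-forms $\alpha$ and $\alpha'$. As $(v,v)$ is constant, pairing with $v$ gives $\alpha' = 0$. Pairing with $\overline z$, we find
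$$
\alpha \, (z, \overline z) = (\overline \partial v, \overline z) = - (v, \overline{\partial z}) = - \overline{(v, \partial z)} = 0.
$$
Thus $v$ is holomorphic. Since it is real, it is constant, and $Y \subset \Omega_v$.
\end{proof}

\subsection{Proofs of Theorems \ref{thmdiscrete} and \ref{thmmonodromy}, and of the corollaries}

\begin{proof}[Proof of Theorem \ref{thmdiscrete}]
Here $G = G_1$. If $\Delta$ is not a lattice, $L^2(\Delta \bs G)$ has no non-zero invariant vector, so the forms $\nu_g$ are balanced by Proposition \ref{propbalanced}. By Proposition \ref{propclassification}, $c = 1$ and $\Omega$ is of type IV. By Lemma \ref{lemgeodesic}, each irreducible component of $Y$ has an open subset in common with some $\Omega_v$, so it is equal to $\Omega_v$.
\end{proof}

To apply this result to algebraic subvarieties, we recall a well known fact, valid for any domain $\Omega$.

\begin{lem} \label{lemvolume}
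Let $V \subset X$ be an irreducible closed algebraic subvariety, and let $Y$ and $\Delta_V$ be as in the introduction. Then $\Delta_V \bs Y$ has finite volume.
\end{lem}

\begin{proof}
We can assume that $\Gamma$ is torsion free. The map $\Delta_V \bs Y \longrightarrow V$ is then bijective over $V_\reg$. Take a smooth compactification of $V_\reg$ with normal crossing boundary. By the Schwarz lemma, the Bergman metric is dominated by a multiple of the Poincar\'e metric on each punctured polydisc at infinity. The Poincar\'e metric has finite volume near the boundary divisor, and the result follows by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmonodromy}]
We can assume that $V \neq X$. By Lemma \ref{lemvolume}, Theorem \ref{thmdiscrete} applies to $\Delta_V$ and $Y$. If $\Delta_V$ is a lattice, it has finite index in $\Gamma$. Otherwise $Y = \Omega_v$, and $\Delta_V$ is the intersection of $\Gamma$ with an algebraic subgroup, namely the stabilizer of the line $\mathbb R v$. It then contains all the elements of $\Gamma$ which lie in its Zariski closure, so it is arithmetic.
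\end{proof}

\begin{proof}[Proof of Corollary \ref{corolheegner}]
We can assume that $\Gamma$ is neat and contained in $\mathrm{SO}(2,n)^0$. If $\Delta_V$ has infinite index, then $Y = \Omega_v$ for some real vector $v$. By neatness, $\Delta_V$ fixes $v$, and by Lemma \ref{lemvolume} it is a lattice in the stabilizer of $v$, whose identity component is $\mathrm{SO}(2,n-1)^0$. Borel's density theorem shows that the space of vectors fixed by $\Delta_V$ is exactly $\mathbb R v$. This space is defined over $\mathbb Q$, so $V$ is a Heegner divisor. Conversely, by the same density theorem, no subgroup of finite index of $\Gamma$ preserves a line, so Heegner divisors have monodromy of infinite index.

For the last claim, the divisor of a modular form has finitely many components $V$ in $X$, and the preimage of each one has $[\Gamma : \Delta_V]$ components.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corolK3}]
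Replacing $S$ by a finite \'etale cover, we can assume that the monodromy takes its values in a neat group $\Gamma$ as above. The period map $S \longrightarrow \Gamma \bs \Omega$ is algebraic by Borel's theorem \cite{borel72}, and the closure $V$ of its image has codimension at most $1$. It is not a Heegner divisor, since the corresponding vector $v \in \Lambda$ would be a Hodge class on every fibre. Hence $\Delta_V$ has finite index in $\Gamma$. Let $S^\circ$ be the preimage of $V_\reg$. The morphism $S^\circ \longrightarrow V_\reg$ is a dominant morphism of smooth connected varieties, so the image of $\pi_1(S^\circ)$ has finite index in $\pi_1(V_\reg)$. This gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroldiscrete}]
Let $\Delta$ be the image of $\rho$. By Remmert's theorem, the image of $S$ in $\Delta \bs \Omega$ is a compact irreducible analytic subset. It has finite volume, and its preimage in $\Omega$ is $Y = f(\widetilde S)$. If $Y = \Omega$, then $\Delta$ is cocompact. Otherwise we apply Theorem \ref{thmdiscrete}; in its second case, $Y$ is a single $\Omega_v$, because $\widetilde S$ is connected. Finally, all lattices of $G$ are arithmetic by Margulis' theorem \cite{margulis}.
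\end{proof}

\section{Quotients of reducible domains} \label{sectionreducible}

We now prove Theorem \ref{thmreducible}. Write $\Omega = \Omega_1 \times \Omega'$ as in Section \ref{sectionflow}, with $\dim \Omega' > 0$. Let $V \subset X$ be an irreducible hypersurface, let $Y$ be a component of its preimage, and let $\Delta = \Delta_V$. Since $\Gamma$ is irreducible, its projections to $G_1$ and $G'$ are dense. Every slice $\Omega_1 \times \{ z' \}$ or $\{ z \} \times \Omega'$ has therefore a dense image in $X$, and consequently
\begin{equation} \label{eqnoslice}
Y \text{ contains no slice } \Omega_1 \times \{ z' \} \text{ and no slice } \{ z \} \times \Omega'.
\end{equation}

The first step is to see that the conclusion of Proposition \ref{propbalanced} cannot hold in this situation.

\begin{lem} \label{leminvariantvector}
The space $L^2(\Delta \bs G)$ contains a non-zero $G_1$-invariant vector.
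\end{lem}

\begin{proof}
Assume the contrary. By Lemma \ref{lemvolume} and Proposition \ref{propbalanced}, the forms $\nu_g$ are balanced. Their restrictions to $T_1$ are not all zero, by \eqref{eqnoslice}. Consider a point of $Y_\reg$ where this restriction does not vanish. Near this point, the projection $Y \longrightarrow \Omega'$ is a submersion, and its fibres are smooth hypersurfaces of $\Omega_1$ with balanced conormal forms. By Proposition \ref{propclassification} and Lemma \ref{lemgeodesic}, $\Omega_1$ is of type IV, and the fibre over $z'$ is an open subset of $(\Omega_1)_{v(z')}$, where $v$ is a smooth real map with $(v,v) = -1$.

Apply $\overline \partial$ to the identity $(z, v(z')) = 0$ on $Y$. We obtain $(z, \overline \partial v(z')) = 0$ for all $[z]$ in an open subset of $(\Omega_1)_{v(z')}$. These vectors $z$ span the hyperplane $v(z')^\perp$, so $\overline \partial v$ is proportional to $v$. As $(v,v)$ is constant, $\overline \partial v = 0$. The real map $v$ is thus constant, and $Y = (\Omega_1)_v \times \Omega'$. This contradicts \eqref{eqnoslice}.
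\end{proof}

For the second step, we use the following consequence of the theorems of Deligne and Andr\'e on algebraic monodromy groups (see \cite{andre} and \cite[\S\S 3--4]{moonen}): the identity component $H$ of the real Zariski closure of $\Delta_V$ in $G$ is semisimple, and $Y$ is contained in an orbit of $H$ which is a totally geodesic complex submanifold of $\Omega$.

\begin{lem} \label{lemdense}
The group $\Delta$ is Zariski dense in $G$.
\end{lem}

\begin{proof}
Suppose first that $H$ is transitive on $\Omega$. Being semisimple, $H$ is stable under the Cartan involution at some point. Its Lie algebra contains the corresponding space $\mathfrak p$, so $H = G$.

Otherwise, $Y$ is equal to the totally geodesic orbit which contains it. We can assume that $o \in Y$. Then $W = T_o Y$ is a complex hyperplane of $T$, and a Lie triple system. If the projection $W \longrightarrow T_1$ is not onto, then $W \supset T'$. If it is onto, the non-zero subspace $W \cap T_1$ is stable under $[\widehat{T_1}, \widehat{T_1}]$, which is the Lie algebra of $K \cap G_1$. Since $\Omega_1$ is irreducible, this gives $W \supset T_1$. As $Y$ is totally geodesic, both cases contradict \eqref{eqnoslice}.
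\end{proof}

\begin{proof}[Proof of Theorem \ref{thmreducible}]
Let $u \in L^2(\Delta \bs G)$ be the vector given by Lemma \ref{leminvariantvector}. Since $G_1$ is normal in $G$, the function $u$ on $G$ is left invariant under $\Delta$ and $G_1$, hence under the closure of $\Delta G_1$. Let $N$ be the identity component of this closure. Its Lie algebra is normalized by $\Delta$, so it is an ideal by Lemma \ref{lemdense}. Thus $G = N \times N'$, where $N$ and $N'$ are products of simple factors, and the projection $\Delta'$ of $\Delta$ to $N'$ is discrete. The function $u$ comes from $\Delta' \bs N'$, and
$$
\int_{\Delta \bs G} \abs{u}^2 = \vol \big( (\Delta \cap N) \bs N \big) \cdot \int_{\Delta' \bs N'} \abs{u}^2.
$$
It follows that $\Delta \cap N$ is a lattice in $N$. In particular it is infinite. An irreducible lattice of $G$ has trivial intersection with every proper product of simple factors, so $N = G$. Hence $\Delta$ is a lattice in $G$, and it has finite index in $\Gamma$.
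\end{proof}

\end{document}
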